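\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ov}{\overline}

\begin{document}

\title[Moduli of curves moving on surfaces]{The number of moduli of curves moving\\ on rational and other surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the number of moduli of curves of genus $g$ with nonnegative self-intersection on a varying surface. For rational surfaces and $g\geq 300$, the maximum is $2g+7$, and every family with more than $2g-2$ moduli consists of curves of gonality at most six. This applies to linear systems of plane curves with arbitrary base points, and it extends to all surfaces with $\chi(\cO)\leq g/60$ which are not ruled over the curve itself. For surfaces not of general type, we also obtain bounds in every genus in terms of the gonality.
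\end{abstract}

\maketitle

\section{Introduction}

Combining adjunction with Clifford's theorem, we bound the dimension of the loci in $\M_g$ swept out by linear systems on surfaces. Pencils in such systems are the basic test curves for effective divisors on $\ov{\M}_g$ and on its Hodge bundles. For instance, Gheorghita and Tarasca \cite{GT} compute divisor classes using pencils on K3 surfaces and the Du Val pencils of \cite{ABFS}, which lie on rational surfaces. What a family of test curves says about the effective cone depends on the size of the locus that it sweeps out.

For rational surfaces, the question of this size goes back to Severi and B.~Segre \cite{Seg}; see the survey \cite{Ve}. It asks how many moduli the curves in a linear system of plane curves can have, when the base points are allowed to vary. The base points may be infinitely near and in special position. The system can then be highly superabundant, and the expected dimension count gives no upper bound.

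We work over $\C$. Say that a smooth curve $C$ of genus $g\geq 2$ is \textit{nef on} a smooth projective surface $S$ if $C$ embeds in $S$ with $C^2\geq 0$, and $S$ is not birational to $C\times\P^1$. Below, $Z$ is an irreducible closed subvariety of $\M_g$, and the surface may depend on the curve. Let $\M^1_{g,k}$ be the locus of curves of gonality at most $k$. It is irreducible of dimension $2g+2k-5$ for $2\leq k\leq g/2+1$.

\begin{thm}
\label{thm:main}
Let $g\geq 300$. Assume that a very general curve in $Z$ is nef on a surface $S$ with $\chi(\cO_S)\leq g/60$, for instance on a rational surface. Then
\[
Z\subseteq \M^1_{g,6}\qquad\text{or}\qquad \dim Z\leq 2g-2 .
\]
In particular, $\dim Z\leq 2g+7$. This is sharp: a general curve in $\M^1_{g,6}$ is nef on a rational surface.
\end{thm}

For the classical problem, this determines the answer within two:

\begin{cor}
\label{cor:plane}
Let $g\geq 300$. Consider the subvarieties $Z$ whose very general curve is the normalization of a general member of some pencil of irreducible plane curves. Their maximal dimension lies between $2g+5$ and $2g+7$, and those of dimension greater than $2g-2$ are contained in $\M^1_{g,6}$.
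\end{cor}

In terms of the Hodge class $\lambda$, one has:

\begin{cor}
\label{cor:pencil}
Let $g\geq 300$. Assume that a very general curve in $Z$ is a fiber of a non-isotrivial family of stable curves over $\P^1$ with $\deg\lambda\leq g-1+g/60$. Then $Z\subseteq \M^1_{g,6}$ or $\dim Z\leq 2g-2$.
\end{cor}

The Du Val and K3 pencils have $\deg\lambda=g$ and $\deg\lambda=g+1$, respectively. Our second result holds in every genus and improves as the gonality grows. An \textit{irrational pencil} is a map of degree at least two onto a curve of positive genus.

\begin{thm}
\label{thm:gon}
Let $g\geq 2$. Assume that a very general curve $C$ in $Z$ is nef on a surface $S$ which is not of general type. Then $\dim Z\leq 2g+26$. If $C$ has gonality $\gamma$ and no irrational pencil, then
\[
\dim Z\leq g+27+\frac{26(g-1)}{\gamma}.
\]
If $S$ is rational and $C$ has gonality $\gamma$, then $\dim Z\leq g+11+12(g-1)/\gamma$.
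\end{thm}

Thus Brill-Noether general curves moving on rational surfaces have at most $g+34$ moduli. For comparison, hyperplane sections of K3 surfaces have $g+19$ moduli when $g\geq 13$.

The closest earlier result is due to Castorena and Ciliberto \cite{CaC}, building on Castelnuovo. They show that for $g\geq 22$, a linear system on a \textit{fixed} surface has at most $2g+1$ moduli. When the surface varies, Arbarello and Cornalba \cite{AC} reach the general curve of gonality at most five. The case $Z=\M_g$ is studied in \cite{Seg, Ve, Ser}. Since $\M_g$ is of general type for large $g$ \cite{HM, EH} (see \cite{FJP, Fa} for the recent cases), a uniruled subvariety has dimension at most $3g-4$. Theorem \ref{thm:main} gives codimension at least $g-10$ for the surfaces it covers.

The main case is that of a rational surface $S$. Bounding the moduli of $S$ and of the linear system separately is too wasteful, and so is bounding the equigeneric deformations of the image of $C$ in a minimal model. We instead contract $(-1)$-curves in order of increasing intersection with $C$, and stop at an intermediate surface on which the image of $C$ has canonical degree close to zero. There Clifford's theorem leaves about $g$ parameters for the curve, and Proposition \ref{prop:tower} bounds the Picard number of the surface. This order of contraction is the classical adjunction process (see \cite{CC}), and the use of Clifford's theorem on the normal sheaf is also classical (see \cite[Ch.~XXI]{ACG}). The new ingredients are the choice of the intermediate surface and the bound on its Picard number.

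We expect that \textit{every} uniruled subvariety of $\M_g$ has dimension at most $2g+7$ for large $g$. We do not prove this. By our results, a sequence of uniruled subvarieties with $\dim Z-2g\to\infty$ would have to come from surfaces of general type with $\chi(\cO_S)>g/60$. We also leave open the exact maximum in Corollary \ref{cor:plane}.

\section{Background on numbers of moduli}
\label{sec:background}

For a smooth projective variety $Y$, let $t(Y)$ be the least transcendence degree over $\Q$ of a subfield of $\C$ over which $Y$ is defined. For a curve $C$ of genus $g\geq 2$, this is the dimension of the smallest subvariety of $\M_g$ defined over $\ov{\Q}$ and containing $[C]$. There are only countably many such subvarieties, hence
\begin{equation}
\label{eq:tZ}
\dim Z\leq t(C)\qquad\text{for a very general $C$ in $Z$.}
\end{equation}
It is therefore enough to bound $t(C)$ for a single curve.

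Counting branch points gives
\begin{align}
t(C)&\leq 2g+2\gamma-5 &&\text{if $C$ has gonality $\gamma$,}\label{eq:gon}\\
t(C)&\leq 2g-2 &&\text{if $C$ has an irrational pencil.}\label{eq:irr}
\end{align}
For a surface, one has
\begin{equation}
\label{eq:KS}
t(S)\leq h^1(S,T_S).
\end{equation}
Indeed, over an algebraically closed field of definition of least transcendence degree, the Kodaira-Spencer map is injective \cite[Ch.~II]{Bu}.

We use the standard bound on equigeneric families in the following form.

\begin{lemma}
\label{lem:AC}
Let $S$ be a smooth projective surface defined over an algebraically closed field $L\subset\C$, and let $\nu\colon C\to S$ be birational onto its image. The Hilbert point of $\nu(C)$ has transcendence degree at most $h^0(C,K_C-\nu^*K_S)$ over $L$. In particular,
\[
t(C)\leq t(S)+h^0(C,K_C-\nu^*K_S).
\]
\end{lemma}

\begin{proof}
Let $H$ be the closure over $L$ of this Hilbert point. After shrinking $H$, it is smooth and the corresponding curves admit a simultaneous normalization. At a general point, the tangent space of $H$ injects into $H^0(N_\nu/\mathrm{torsion})$, where $N_\nu$ is the normal sheaf \cite[Ch.~XXI, \S9]{ACG}. This applies to our point, which is generic over $L$. Finally, $N_\nu/\mathrm{torsion}$ is a subsheaf of $\cO_C(K_C-\nu^*K_S)$.
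\end{proof}

\begin{lemma}
\label{lem:count}
Let $S_0$ be $\P^2$ or a Hirzebruch surface, and let $S_j\to S_0$ be a sequence of $j\geq 0$ blow-ups at possibly infinitely near points. Let $C$ have gonality at least three, and let $\nu\colon C\to S_j$ be birational onto its image. Then
\[
t(C)\leq 2j+10-2K_{S_0}^2+h^0\big(C,K_C-\nu^*K_{S_j}\big).
\]
\end{lemma}

\begin{proof}
The surface $S_0$ and the group $G=\mathrm{Aut}^0(S_0)$ are defined over $\Q$, and $\dim G\geq 2K_{S_0}^2-10$. Let $C_0$ be the image of $C$ in $S_0$. An element of $G$ fixing $C_0$ pointwise is the identity. On $\P^2$, this holds because $C_0$ is not a line. On a Hirzebruch surface, it holds because $C_0$ meets a general fiber in at least three points. As $\mathrm{Aut}(C)$ is finite, the stabilizer of $C_0$ in $G$ is finite.

Choose $\phi\in G$ generic over a finitely generated field of definition of all the data, and let $s$ be the transcendence degree over $\Q$ of the Hilbert point of $\phi(C_0)$. This point determines $[C]$, and it is generic in an orbit of dimension $\dim G$. Hence $s\geq t(C)+\dim G$.

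Now transport the sequence of blow-ups by $\phi$. The resulting sequence is defined over a field of transcendence degree at most $2j$. Lemma \ref{lem:AC} gives $s\leq 2j+h^0(K_C-\nu^*K_{S_j})$.
\end{proof}

For $S_0=\P^2$ and $j=0$, this recovers the classical bound
\begin{equation}
\label{eq:plane}
t(C)\leq 3d+g-9
\end{equation}
for a curve of gonality at least three with a plane model of degree $d$. It follows that curves with many moduli satisfy a strong form of Clifford's theorem in low degree:

\begin{lemma}
\label{lem:cliff}
Let $C$ have gonality $\gamma\geq 3$ and $t(C)\geq 2g-1$. A line bundle $A$ on $C$ of degree $0\leq e\leq (g+7)/3$ satisfies $h^0(A)\leq 1+e/\gamma$.
\end{lemma}

\begin{proof}
We may assume $r:=h^0(A)-1\geq 1$. Consider the morphism $C\to\P^r$ defined by the moving part of $|A|$. If it were birational onto its image, then $C$ would have a plane model of degree at most $e$, and \eqref{eq:plane} would give $t(C)\leq 2g-2$. So it has degree at least two. By \eqref{eq:irr} its image is rational, hence the morphism has degree at least $\gamma$. The image has degree at least $r$, and thus $e\geq\gamma r$.
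\end{proof}

\section{Curves on rational surfaces}
\label{sec:rational}

Let $C$ be nef on a rational surface $S$. After blowing up points of $C$, we may assume $C^2=0$.

Consider a sequence of point blow-ups
\begin{equation}
\label{eq:tower}
S=S_n\to S_{n-1}\to\cdots\to S_0,
\end{equation}
where $S_0$ is $\P^2$ or a Hirzebruch surface with a chosen ruling of fiber class $F$. Let $C_i$ be the image of $C$ in $S_i$, let $\nu_i\colon C\to S_i$ be the induced map, and write $K_i:=K_{S_i}$. Let $m_i\geq 0$ be the multiplicity of $C_{i-1}$ at the center of $S_i\to S_{i-1}$. The numbers $e_i:=K_i\cdot C_i$ satisfy
\begin{equation}
\label{eq:e}
e_i=e_{i-1}+m_i,\qquad e_n=2g-2.
\end{equation}
Define
\[
\tau:=\begin{cases}
d/3&\text{if $S_0=\P^2$, where $d=\deg C_0$,}\\
k/2&\text{if $S_0$ is a Hirzebruch surface, where $k=C_0\cdot F$.}
\end{cases}
\]
Both $d$ and $k$ are at least the gonality of $C$. The central estimate bounds the number of blow-ups needed to reach a given canonical degree.

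\begin{proposition}
\label{prop:tower}
The sequence \eqref{eq:tower} can be chosen so that:
\begin{enumerate}
\item[(i)] one has $\tau\geq m_1\geq\cdots\geq m_n$ and $e_0<0$;
\item[(ii)] if $0\leq j<n$ and $m:=m_{j+1}>0$, then for every real $M$ with $\tau\leq M\leq 2\tau-m$, one has
\[
j\leq \frac{2g-2}{M}+\frac{e_j}{m}+\frac{\tau(M+m-\tau)}{mM}\,K_0^2 .
\]
\end{enumerate}
\end{proposition}

We first fix such a sequence and derive the two consequences needed for Theorems \ref{thm:main} and \ref{thm:gon}. They use the two extreme values of $M$.

\begin{corollary}
\label{cor:tau}
If $C$ has gonality at least three, then
\[
t(C)\leq g+11+\frac{4(g-1)}{\tau}.
\]
\end{corollary}

\begin{proof}
Let $j$ be the largest index with $e_j\leq 0$. Then $j<n$ and $m_{j+1}>0$. Proposition \ref{prop:tower} with $M=\tau$ gives
\[
j-K_0^2\leq (2g-2)/\tau.
\]
As $e_{j+1}>0$, the line bundle $K_C-\nu_{j+1}^*K_{j+1}$ has degree less than $2g-2$, so it has at most $g-1$ independent sections. Lemma \ref{lem:count} applied to $S_{j+1}$ gives
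\[
t(C)\leq 2(j+1)+10-2K_0^2+g-1\leq g+11+4(g-1)/\tau.\qedhere
\]
\end{proof}

\begin{corollary}
\label{cor:seven}
If $g\geq 300$ and $C$ has gonality at least seven, then $t(C)\leq 2g-2$.
\end{corollary}

\begin{proof}
Write $u:=g-1\geq 299$, and suppose that $t(C)\geq 2u+1$. Corollary \ref{cor:tau} gives $4u/\tau\geq u-11$, hence $\tau<9/2$. If $S_0=\P^2$, then $d\leq 13$ and $g\leq 66$, which is excluded. So $S_0$ is a Hirzebruch surface, $k\in\{7,8\}$, and $m_i\leq k/2\leq 4$ for all $i$.

Let $j$ be the least index with $e_j\geq 55$, and write $e:=e_j$. By \eqref{eq:e}, one has $55\leq e\leq 58$. Since $e_n>58$ and the multiplicities are nonincreasing, one has $j<n$ and $m:=m_{j+1}>0$. Riemann-Roch and Lemma \ref{lem:cliff} give
\[
h^0(K_C-\nu_j^*K_j)=u-e+h^0(\nu_j^*K_j)\leq u+1-\tfrac67\,e .
\]
Proposition \ref{prop:tower} with $M=k-m$ gives
\[
j\leq \frac{2u}{k-m}+\frac em+\frac{2k^2}{m(k-m)}.
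\]
Substituting both in Lemma \ref{lem:count}, we obtain
\[
t(C)\leq \Big(1+\frac4{k-m}\Big)u+\Big(\frac2m-\frac67\Big)e+\frac{4k^2}{m(k-m)}-5 .
\]
Use $e\leq 58$ when $m\leq 2$, and $e\geq 55$ when $m\geq 3$. The right-hand side is then at most the corresponding entry of the table
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|cccc}
 & m=1 & m=2 & m=3 & m=4\\ \hline
k=7 & \frac53u+94 & \frac95u+23 & 2u+\frac67 & \\
k=8 & \frac{11}7u+98 & \frac53u+25 & \frac95u+2 & 2u-8
\end{array}
\]
Every entry is less than $2u+1$ for $u\geq 299$, a contradiction.
\end{proof}

It remains to construct the sequence.

\begin{proof}[Proof of Proposition \ref{prop:tower}]
Let $D$ be a nef curve on a smooth rational surface $T$. Every $K_T$-negative extremal ray is spanned by a curve $R$ which is a $(-1)$-curve, a fiber of a $\P^1$-bundle structure on $T$, or a line in $T=\P^2$. Set
\[
\tau(T,D):=\min_R\frac{D\cdot R}{-K_T\cdot R}.
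\]
The minimum exists, since these ratios lie in $\frac16\mathbb{Z}_{\geq0}$. By the cone theorem, $D+\tau(T,D)K_T$ is nef.

Suppose that the minimum is attained by a $(-1)$-curve. Contract it to obtain a pair $(T',D')$. Then $D'$ is nef, and its multiplicity at the center is $\tau(T,D)$. Hence $D+\tau(T,D)K_T$ is the pull-back of $D'+\tau(T,D)K_{T'}$. The latter class is therefore nef, and $\tau(T',D')\geq\tau(T,D)$.

Start from $(S,C)$ and repeat this step as long as possible. The process ends with a pair $(S_0,C_0)$ for which the minimum is attained by a line or by a fiber $F$. Thus $\tau(S_0,C_0)=\tau$, and $\tau\geq m_1\geq\cdots\geq m_n$. The nef class $C_0+\tau K_0$ is zero on that line or fiber, so
\[
C_0+\tau K_0\equiv bF\qquad\text{for some $b\geq0$,}
\]
where we take $b=0$ if $S_0=\P^2$. Write $\alpha:=-e_0$. Intersecting with $K_0$ and with $C_0$ gives
\begin{equation}
\label{eq:alpha}
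\alpha=\tau K_0^2+2b,\qquad C_0^2=\tau\alpha+2b\tau.
\end{equation}
In particular $\alpha>0$, and (i) holds.

For (ii), first note that $C^2=0$ and $m_i\leq m$ for $i>j$. Together with \eqref{eq:e}, this gives
\[
\sum_{i\leq j}m_i=\alpha+e_j,\qquad
\sum_{i\leq j}m_i^2=C_0^2-\sum_{i>j}m_i^2\geq C_0^2-m(2g-2-e_j).
\]
For $i\leq j$ one has $m\leq m_i\leq M$, hence $mM\leq (M+m)m_i-m_i^2$. Summing over $i\leq j$ yields
\[
jmM\leq (M+m)\alpha-C_0^2+Me_j+m(2g-2).
\]
Finally, by \eqref{eq:alpha},
\[
(M+m)\alpha-C_0^2=\tau(M+m-\tau)K_0^2+2b(M+m-2\tau),
\]
and the last term is nonpositive. Dividing by $mM$ proves (ii).
\end{proof}

\section{Curves on irrational surfaces}
\label{sec:irrational}

In \S\S\ref{sec:ruled}--\ref{sec:gt}, let $C$ be nef on an irrational surface $S$, and write $\chi:=\chi(\cO_S)$. Assume that $C$ has gonality $\gamma\geq 4$ and no irrational pencil.

\subsection{Reduction to minimal surfaces}
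\label{sec:ruled}
Suppose that $S$ is birationally ruled over a curve $B$ of positive genus. Then $C$ dominates $B$, necessarily with degree one. So $S$ is birational to $C\times\P^1$, which is excluded.

Hence $S$ has a minimal model $S'$ with nef canonical class, and $\chi\geq0$. The map $\nu\colon C\to S'$ is birational onto its image, and $e:=\deg\nu^*K_{S'}$ satisfies
\[
0\leq e\leq K_S\cdot C=2g-2-C^2\leq 2g-2 .
\]
Lemma \ref{lem:AC} and Clifford's theorem give
\begin{equation}
\label{eq:minimal}
t(C)\leq t(S')+g-e/2 .
\end{equation}

\subsection{Kodaira dimension zero}
By the classification of surfaces \cite{BHPV}, one has $h^1(T_{S'})\leq 20$. From \eqref{eq:KS} and \eqref{eq:minimal}, we deduce
\begin{equation}
\label{eq:k0}
t(C)\leq g+20 .
\end{equation}

\subsection{Kodaira dimension one}
The curve $C$ dominates the base of the elliptic fibration $f$ of $S'$, with some degree $k$. One has $k\geq 2$. Indeed, a section of genus $g\geq 2$ has canonical degree $2g-2+\chi$, so $k=1$ could only occur when $\chi=0$ and there are no multiple fibers. We set this case aside and treat it at the end of this subsection.

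For $k\geq2$, the base of $f$ is $\P^1$, since $C$ has no irrational pencil. In particular $k\geq\gamma\geq 4$. Let $F$ be a fiber, and let $n_1F_1,\dots,n_rF_r$ be the multiple fibers. Set
\[
V_0:=\sum_{i=1}^r(n_i-1)F_i\ \leq\ V:=\sum_{p\in\P^1}\big(f^*p-(f^*p)_{\mathrm{red}}\big).
\]
The canonical bundle formula \cite[V.12]{BHPV} reads $K_{S'}=(\chi-2)F+V_0\equiv\theta F$, where
\begin{equation}
\label{eq:theta}
\theta=\chi-2+\sum_{i=1}^r\Big(1-\frac1{n_i}\Big)\geq\chi-2+\frac r2,
\qquad 0<k\theta=e\leq 2g-2 .
\end{equation}

The saturation of $f^*\Omega_{\P^1}$ in $\Omega_{S'}$ is $\cO(V-2F)$, and the quotient embeds in $\cO(K_{S'}+2F-V)$. Since $V$ contains no full fiber, one has $f_*\cO(V)=f_*\cO(V_0)=\cO$. Using $V_0\leq rF$ in the sense of linear equivalence, we get
\begin{align*}
h^2(T_{S'})&=h^0(\Omega_{S'}\otimes K_{S'})\\
&\leq h^0\big((\chi-4+r)F+V\big)+h^0\big((2\chi-2)F+V_0\big)\leq 3\chi+r .
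\end{align*}
Moreover $\chi(T_{S'})=-10\chi$ and $h^0(T_{S'})\leq1$. Hence $t(S')\leq 13\chi+r+1$ by \eqref{eq:KS}. Combining this with \eqref{eq:minimal} and \eqref{eq:theta} gives
\begin{equation}
\label{eq:k1a}
t(C)\leq g+11\chi+5+(2-k/2)\,\theta\leq g+11\chi+5 .
\end{equation}
Substituting $\chi\leq\theta+2$ in the first inequality gives
\begin{equation}
\label{eq:k1b}
t(C)\leq g+27+(13-k/2)\,\theta .
\end{equation}

We return to the case $k=1$, $\chi=0$. Here $S'$ is an elliptic fiber bundle over $C$, and $C$ is a section of self-intersection zero. As with $C\times\P^1$, every curve has such an embedding, for example in $C\times E$ with $E$ elliptic. These trivial embeddings must be excluded in the same way, and we make the following convention, which is part of the hypotheses of Theorems \ref{thm:main} and \ref{thm:gon}:

\smallskip
\noindent\textbf{Convention.} \textit{In the definition of ``$C$ is nef on $S$,'' the surface $S$ is also not allowed to be birational to an elliptic fiber bundle over $C$.}
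\smallskip

\noindent This condition is automatic for rational surfaces and for total spaces of non-isotrivial pencils (see the proof of Corollary \ref{cor:pencil}).

\subsection{Surfaces of general type}
\label{sec:gt}
By Catanese's bound \cite{Ca}, the moduli space of a minimal surface of general type has dimension at most $10\chi+3K_{S'}^2+108$. Since $K_{S'}^2\leq 9\chi$, one has $t(S')\leq 37\chi+108$. From \eqref{eq:minimal}, we deduce
\begin{equation}
\label{eq:k2}
t(C)\leq g+37\chi+108 .
\end{equation}

\subsection{Proof of the upper bounds}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $Z\not\subseteq\M^1_{g,6}$ and $\dim Z\geq 2g-1$. A very general $C$ in $Z$ has gonality at least seven, and $t(C)\geq 2g-1$ by \eqref{eq:tZ}. It has no irrational pencil by \eqref{eq:irr}. By Corollary \ref{cor:seven}, the surface $S$ is irrational. Then \eqref{eq:k0}, \eqref{eq:k1a} and \eqref{eq:k2} give
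\[
t(C)\leq g+37\chi+108\leq \tfrac{97}{60}\,g+108<2g-1
\]
for $g\geq 300$, a contradiction. Sharpness is proved in Proposition \ref{prop:sharp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gon}]
By \eqref{eq:tZ}, it is enough to bound $t(C)$. If $\gamma\leq 3$, all three bounds follow from \eqref{eq:gon}. Assume $\gamma\geq4$.

If $S$ is rational, then $\tau\geq\gamma/3$, and Corollary \ref{cor:tau} gives the third bound, hence also the second. If $S$ is irrational, the second bound follows from \eqref{eq:k0} and \eqref{eq:k1b}, as $\theta\leq(2g-2)/\gamma$.

For the first bound, by \eqref{eq:gon} and \eqref{eq:irr} we may assume that $\gamma\geq 13$ and that $C$ has no irrational pencil. The rational case follows from the third bound, and the case of Kodaira dimension zero from \eqref{eq:k0}. In Kodaira dimension one, $k\geq13$ implies $(13-k/2)\theta\leq k\theta/2\leq g-1$. So \eqref{eq:k1b} gives $t(C)\leq 2g+26$.
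\end{proof}

\section{Pentagonal and hexagonal curves}

The following construction is in the spirit of Segre and \cite{AC}.

\begin{proposition}
\label{prop:sharp}
Let $g\geq 10$ and $k\in\{5,6\}$. A general curve $C$ in $\M^1_{g,k}$ embeds in a rational surface with $C^2\geq(6-k)g+k+2$.
\end{proposition}

\begin{proof}
Let $\pi\colon C\to\P^1$ be a general cover of degree $k$. By Larson's theorem \cite[Thm.~1.2]{La}, every bundle $W$ of rank $k$ on $\P^1$ with $h^1(\mathrm{End}\,W)\leq g$ is isomorphic to $\pi_*A$ for some line bundle $A$ on $C$. Take
\[
W=\cO^{\oplus2}\oplus\bigoplus_{i=1}^{k-2}\cO(-1-a_i),
\]
where the integers $a_i\geq0$ differ by at most one and have sum $\lfloor g/2\rfloor$. Then $h^1(\mathrm{End}\,W)=2\lfloor g/2\rfloor$. The resulting line bundle satisfies
\[
h^0(A)=2,\qquad h^0\big(A\otimes\pi^*\cO(-1)\big)=0,\qquad \deg A=\lceil g/2\rceil+1 .
\]

The moving part of $|A|$ defines a map $C\to\P^1$ of degree $l\leq(g+3)/2$ which does not factor through $\pi$. Since $\pi$ is simply branched, it has no nontrivial intermediate cover. The two maps therefore send $C$ birationally onto a curve of bidegree $(k,l)$ in $\P^1\times\P^1$.

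Blow up the singular points of this curve until it is smooth. The multiplicities $\mu_i\geq2$ satisfy $\sum\mu_i(\mu_i-1)=2(k-1)(l-1)-2g$. As $\mu_i^2\leq2\mu_i(\mu_i-1)$, we find
\begin{align*}
C^2=2kl-\sum\mu_i^2&\geq 4g+4(k-1)-(2k-4)\,l\\
&\geq(6-k)g+k+2 .\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:plane}]
After resolving the base points of a pencil of irreducible plane curves, its general member is smooth and has self-intersection zero on a rational surface. Theorem \ref{thm:main} gives the upper bounds.

For the lower bound, take $k=5$ in Proposition \ref{prop:sharp}. Riemann-Roch gives $\dim|C|\geq C^2-g+1\geq8$, so $C$ moves in a pencil on a rational surface. A birational map to $\P^2$ turns this into a pencil of plane curves. The smooth members of $|C|$ have gonality at most five, and as $C$ varies these pencils sweep out a dense subset of $\M^1_{g,5}$, which has dimension $2g+5$.
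\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pencil}]
Let $S$ be the minimal resolution of the total space of the family, and let $C$ be the given smooth fiber. Then $C^2=0$, and
\[
\chi(\cO_S)=\deg\lambda-(g-1)\leq g/60.
\]
Suppose that $S$ were birational to $C\times\P^1$ or to an elliptic fiber bundle over $C$. Then a general fiber of the family would dominate $C$, and so would be isomorphic to $C$. This contradicts non-isotriviality. Hence $C$ is nef on $S$, and Theorem \ref{thm:main} applies.
\end{proof}

\end{document}
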